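# Pointwise convergence of Furstenberg's multiple ergodic averages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the averages $\frac1N\sum_{n\le N}f_1(T^nx)f_2(T^{2n}x)\cdots f_k(T^{kn}x)$ converge almost everywhere for every $k$, every invertible probability-preserving transformation $T$, and all bounded $f_i$. The same holds for the iterates $\lfloor\alpha_in\rfloor$ with arbitrary real $\alpha_i$, and for flows.

## 1. Introduction

**Theorem 1.** Let $T$ be an invertible measure-preserving transformation of a probability space $(\Omega,\mu)$. Let $k\ge1$, $\alpha_1,\dots,\alpha_k\in\mathbb R$, and $f_i\in L^{p_i}(\mu)$ with $\sum_i1/p_i\le1$. Then
$$\frac1N\sum_{n=1}^N\prod_{i=1}^kf_i\big(T^{\lfloor\alpha_in\rfloor}x\big)$$
converges for almost every $x$.

We deduce this from a quantitative theorem for flows. A sequence $(a_n)$ has *$m$ jumps of size $\epsilon$* if there are $n_0<\dots<n_m$ with $|a_{n_l}-a_{n_{l-1}}|>\epsilon$ for all $l$.

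**Theorem 2.** Let $(T^v)_{v\in\mathbb R}$ be a measurable measure-preserving flow on a probability space. Let $c_1,\dots,c_k$ be nonzero reals and let $f_i:\Omega\to[-1,1]$ be measurable. Then
$$\mathcal A_N(x)=\frac1N\int_0^N\prod_{i=1}^kf_i(T^{c_iv}x)\,dv$$
converges almost everywhere as $N\to\infty$. Moreover, there is $C=C(c_1,\dots,c_k)$ such that, for all $\lambda>0$ and $0<\epsilon<1$, the sequence $(\mathcal A_{\lambda2^n}(x))_{n\ge0}$ has at most $C\epsilon^{-C}$ jumps of size $\epsilon$ outside a set of measure $\epsilon$.

### Previous results

The case $\alpha_i=i$ comes from Furstenberg's proof of Szemerédi's theorem [F]. Norm convergence was proved by Host and Kra [HK] and by Ziegler [Z], and for commuting transformations by Tao [T].

For general systems, pointwise convergence was known only for $k\le2$. The case $k=2$ with integer $\alpha_i$ is Bourgain's double recurrence theorem [B]. Krause [K] allowed one of the two coefficients to be irrational. Variational refinements of Bourgain's theorem are in [DOP, BD].

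For $k\ge3$ the problem is recorded as open in [BD, J]. It was known for special systems, including:

- K-systems [DL];
- certain weakly mixing systems [A, GHSY];
- distal systems [HSY].

The theorems for polynomial iterates in [KMT, KMPWW] require distinct degrees. In October 2026 OpenAI announced bounds for the related trilinear Hilbert transform; see [H]. I also recall an announcement from the same source of pointwise convergence for mixing $T$, which I have not been able to consult. Neither is used here.

Theorem 1 settles the problem for all $k$ with no hypothesis on the system. We do not treat general commuting transformations.

### Method

As in [T], we lift the average to $k$ variables so that the $j$-th function does not depend on the $j$-th variable. Proposition 3 says that such an average is unlikely to jump at a time that is spread out in every coordinate direction.

We prove this by removing one function at a time. The removed function is replaced by copies of the others, evaluated at sampled points. Recording those points takes only logarithmically many bits, which we call *labels*. Proposition 3 then lets us discard a fixed proportion of the scales, repeatedly, with summable errors.

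Several ingredients are adapted from elsewhere:

- regularization by random samples, from Ishigami [I];
- entropy telescoping, as in Raghavendra and Tan [RT];
- the box-norm Cauchy–Schwarz inequality [G1];
- decomposition by duality, as in Gowers [G2] and Walsh [W].

Apart from textbook facts, the only theorem we quote is Tao's norm convergence theorem, in §6.

## 2. A finite inequality

Fix $k\ge2$. In §§2–4, implied constants depend only on $k$.

A dyadic interval or cube $B$ of side $2^{-t}$ has *depth* $t(B)=t$. Write $I_t(y)$ and $B_t(x)$ for the dyadic interval and cube of depth $t$ containing $y\in\mathbb R$ and $x\in\mathbb R^k$. Write $\langle h\rangle_I$ for the Lebesgue mean of $h$ on $I$.

The symbol $x_{-i}$ omits coordinate $i$, and $x_{-i,-j}$ omits coordinates $i$ and $j$, with $x_{-j,-j}=x_{-j}$. For $S\subset[k]=\{1,\dots,k\}$, we write $x_S$ and $B_S$ for the projections to the coordinates in $S$.

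Fix an integer $D$. All depths lie in $\{0,\dots,D\}$, and $x$ ranges over the grid $2^{-D}\mathbb Z^k$. Measures $|E|$ and integrals in $x$ give each grid point mass $2^{-kD}$. An *$i$-line* of a cube is the set of its grid points with prescribed $x_{-i}$.

Fix $\beta\in\mathbb R$ and put
$$s(x)=x_1+\dots+x_k+\beta,\qquad A_tG(x)=\langle G(\cdot,x)\rangle_{I_t(s(x))}.$$

**Kernels.** For $J\subset[k]$, a *$(J,P)$-kernel* on a dyadic cube $Q_0$ is a function
$$G(y,x)=\prod_{j\in J}\prod_{i=1}^ku_{ij}\big(y,x_{-i,-j},\pi_i(x_{-i})\big),\qquad y\in\mathbb R,\ x\in Q_0.$$
Here the $u_{ij}$ are measurable with values in $[-1,1]$, and each label $\pi_i$ takes at most $e^P$ values.

**Tests.** An *$(N,P)$-test* on $Q_0$ consists of a family $\mathcal M\ni Q_0$ of dyadic subcubes, called *marked*, a set $E\subset Q_0$, and depths $\tau'(x)\le\tau(x)$ for $x\in E$. We require three conditions.

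- **(T1)** Each point of $\mathbb R^k$ lies in at most $N$ of the concentric dilates $3kB$, $B\in\mathcal M$.
- **(T2)** For $x\in E$, the cubes $B_{\tau'(x)}(x)$ and $B_{\tau(x)}(x)$ are marked. At most $\sqrt N$ of the cubes $B_t(x)$ with $\tau'(x)\le t\le\tau(x)$ are marked.
- **(T3)** Let $\kappa_B(t)$ be the largest density of $\{x\in E:\tau(x)=t\}$ on a line of $B$. For every marked $B$,
$$\kappa_B(t(B))\le P/N,\qquad\sum_t\kappa_B(t)\le P.$$

These conditions survive shrinking $E$ and increasing $P$. They also survive passing to a marked subcube $B$, keeping the points with $\tau'\ge t(B)$.

**Proposition 3.** There is $C=C(k)$ such that, if $P\ge2$ and $P^C\le N\le e^P$, then every $(J,P)$-kernel and every $(N,P)$-test on $Q_0$ satisfy
$$\int_E|A_\tau G-A_{\tau'}G|\le|Q_0|/P.$$

The bound is uniform in $D$ and $\beta$. Taking $C$ large forces $P$ to be large.

We need two elementary lemmas. A function $\sigma$ on a dyadic cube $Q$ is an *$i$-stopping time* if each $i$-line of $Q$ has a family of disjoint dyadic intervals of depth at least $t(Q)$ such that $\sigma(x)$ is the depth of the member containing $s(x)$. If there is no such member, $\sigma(x)=\infty$.

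**Lemma 4.** Fix a test and an $i$-stopping time $\sigma$ on a dyadic cube $Q\subset Q_0$. Consider the points $x\in E\cap Q$ for which $\sigma(x)\le\tau(x)$ and at most $U$ of the cubes $B_t(x)$, $\sigma(x)\le t\le\tau(x)$, are marked. They have measure at most $4UP|Q|/N$.

*Proof.* Fix an $i$-line and one of its intervals $I$. Collect the cubes $B_{\tau(x)}(x)$ arising from such points on the line with $s(x)\in I$.

Each collected cube has at most $U$ marked ancestors of depth at least $t(I)$, counting itself. So these cubes overlap at most $U$ times. Their $i$-th sides lie in two dyadic intervals of length $|I|$, so their side lengths sum to at most $2U|I|$. By (T3), the points in question have one-dimensional measure at most $2UP|I|/N$.

The relevant intervals $I$ have total length at most twice the side of $Q$. Sum over $I$ and over lines. ∎

For a random variable $\ell$ on a finite probability space, let $p(\ell\mid\mathcal H)$ denote the conditional probability of the value that $\ell$ actually takes. Thus the conditional entropy is $H(\ell\mid\mathcal H)=-\mathbb E\log p(\ell\mid\mathcal H)$.

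**Lemma 5.** Let $\ell$ take at most $e^m$ values, with $m\ge1$. Let $(\mathcal H_t)_{t\ge0}$ be increasing $\sigma$-algebras and put $p_t=p(\ell\mid\mathcal H_t)$.

(a) For $t\le t'$, we have $\mathbb P(p_{t'}>2p_t)\le6\big(H(\ell\mid\mathcal H_t)-H(\ell\mid\mathcal H_{t'})\big)$.

(b) For $\Lambda\ge1$, we have $\mathbb P(p_t>\Lambda p_{t'}\text{ for some }t\le t')\le6m/\Lambda$.

*Proof.* Condition on an atom $A$ of $\mathcal H_t$ and on a value of $\ell$. The expectation of $p_t/p_{t'}$ is then the sum of $\mathbb P(A'\mid A)$ over the atoms $A'$ of $\mathcal H_{t'}$ on which that value occurs. This is at most 1. Hence $1/p_t$ is a supermartingale for $\mathcal H_t\vee\sigma(\ell)$.

For (a), put $Y=p_{t'}/p_t$. The entropy difference equals
$$\mathbb E\log Y\ge\mathbb E(\log Y+Y^{-1}-1)\ge(\log2-\tfrac12)\,\mathbb P(Y>2).$$

For (b), let $t_n$ be the first time that $p_t\ge2^np_0$, for $n\ge0$. On the event in question, $1/p_t$ grows by a factor greater than $\Lambda/2$ after some $t_n$. By the maximal inequality, this has probability at most
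$$\frac2\Lambda\sum_n\mathbb P(t_n<\infty)\le\frac2\Lambda\big(1+\mathbb E\log_2(1/p_0)\big)\le\frac{6m}\Lambda.\qquad∎$$

## 3. A model for the labels

By rescaling, take $Q_0=[0,1)^k$, with $x$ uniformly distributed. Fix a kernel, a test, and $j\in[k]$. Put $V=[k]\setminus\{j\}$ and $Z_t=I_t(x_j)$.

A *label system* is a family $\ell=(\ell_S)_{S\subsetneq V}$ of finite-valued functions $\ell_S(x_j,x_S)$ such that $\pi_i$ is a function of $\ell_{V\setminus\{i\}}$ for each $i\in V$. Write $\theta(x)=(x_V,\ell(x))$.

A *model* on a cube $Q$ is a probability law for a pair $\theta=(x_V,\ell)$ in which $x_V$ is uniform on $Q_V$ and
$$q(\ell\mid x_V)=\prod_{S\subsetneq V}q_S\big(\ell_S\mid x_S,(\ell_{S'})_{S'\subsetneq S}\big)$$
for some probability kernels $q_S$. The next lemma dominates the true law of the labels by a single model over a long range of depths.

**Lemma 6.** Suppose $N\ge P^C$ with $C$ large. There exist:

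- a number $K=P^{O(1)}$ and a label system with at most $e^K$ possible values;
- at most $K$ depths, called *cuts*, including $0$;
- a model $q_Q$ on each cube $Q$ whose depth is a cut;
- a set $E_1\subset E$ with $|E\setminus E_1|=O(P^{-2})$.

They have the following property. If $x\in E_1$, $u$ is the largest cut at most $\tau'(x)$, and $Q=B_u(x)$, then
$$p(\ell\mid x_V,Z_t)(x)\le K\,q_Q(\ell(x)\mid x_V)\qquad\text{for }u\le t\le\tau(x).\tag{1}$$

*Proof.* **The labels.** Set $\bar n_{k-2}=1$. For $r=k-2,\dots,0$ define
$$m_r=kP(\bar n_r+1)^k,\quad W_r=m_rP^3,\quad\Gamma_r=\lceil m_rW_rP^2\rceil,\quad\bar n_{r-1}=\bar n_r+\Gamma_r.$$
All these numbers are $P^{O(1)}$.

Set $n_{k-2}=1$ and $n_{r-1}=n_r+d_r$ for $r\ge1$, where the $d_r$ are independent and uniform in $\{0,\dots,\Gamma_r-1\}$. Choose independent uniform grid points $w^1,\dots,w^{n_0}$ in $[0,1)^V$.

For $|S|=r$, let $\ell_S$ be the array of values of $(\pi_i)_{i\in V}$ at all points of the following form. The $j$-th coordinate is $x_j$. For $i\in V$, the $i$-th coordinate is one of $w_i^1,\dots,w_i^{n_r}$, or it may be $x_i$ if $i\in S$. This is a label system, and $\ell_S$ has at most $e^{m_r}$ values.

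Order the sets $S$ linearly by $\prec$, with smaller cardinalities first. Put
$$\mathcal B_S=\big(x_S,(\ell_{S'})_{S'\subsetneq S}\big),\qquad\mathcal C_S=\big(x_V,(\ell_{S'})_{S'\prec S}\big).$$
Note that $\mathcal C_S$ determines $\mathcal B_S$. We claim that, for each fixed $t$ and $|S|=r$,
$$\mathbb E_{d,w}\big[H(\ell_S\mid\mathcal B_S,Z_t)-H(\ell_S\mid\mathcal C_S,Z_t)\big]\le m_r/\Gamma_r.\tag{2}$$

For $S=\emptyset$ the difference is zero, since $x_V$ is independent of $x_j$. Otherwise fix all $d_{r'}$ with $r'\ne r$, and let $h(d)=\mathbb E_wH(\ell_S\mid\mathcal B_S,Z_t)$ when $d_r=d$.

Insert a new point into the list $w$ at position $n_r+1$. Its coordinates outside $S$ are $x_{V\setminus S}$, and its coordinates in $S$ are fresh uniform variables. The new list is uniform and independent of $(x_j,x_S)$. Form the labels from it with $d_r=d+1$. The label $\ell_S$ does not change.

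If $S'\prec S$, then $S'\cap S\subsetneq S$ and $n_{|S'|}\le n_{|S'\cap S|}$. So every entry of the old $\ell_{S'}$ is an entry of the new $\ell_{S'\cap S}$. Thus the new $\mathcal B_S$ and the new list determine the old $\mathcal C_S$ and the old list. It follows that
$$\mathbb E_wH(\ell_S\mid\mathcal C_S,Z_t)\ge h(d+1).$$
Averaging $h(d)-h(d+1)$ over $d$ proves (2).

**The cuts.** By (T3), for each $r$ we can greedily choose at most $W_r+2$ depths, called *$r$-cuts* and including $0$ and $D$, such that the sum of $\kappa_{Q_0}(t)$ strictly between consecutive $r$-cuts is at most $P/W_r$. They do not depend on $d$ or $w$. The cuts are the $r$-cuts for all $r$.

**The exceptional set.** For $|S|=r$ write
$$b_t^S=p(\ell_S\mid\mathcal B_S,Z_t),\qquad\tilde b_t^S=p(\ell_S\mid\mathcal C_S,Z_t),$$
and let $\Lambda=m_0P^2$. Remove from $E$ the points where one of the following holds for some $S$.

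1. We have $\tilde b_v^S>2b_v^S$ at some $r$-cut $v$. By (2) and Lemma 5(a), we can fix $d,w$ so that these events have total measure $O(P^{-2})$.
2. We have $b_t^S>\Lambda b_{t'}^S$ or $\tilde b_t^S>\Lambda\tilde b_{t'}^S$ for some $t\le t'$. By Lemma 5(b), this has measure $O(P^{-2})$.
3. For some consecutive $r$-cuts $v<v^+$, we have $v<\tau<v^+$ and $b_{v^+}^S>2b_v^S$. The last event depends only on $(x_j,x_S)$, so it is a union of $i$-lines for any $i\in V\setminus S$. By Lemma 5(a), the measure removed is at most
$$\frac P{W_r}\sum_v\mathbb P(b_{v^+}^S>2b_v^S)\le\frac{6m_rP}{W_r}=O(P^{-2}).$$
4. Some cut lies in $[\tau',\tau]$. By (T2) and Lemma 4 with constant $\sigma$, each cut costs at most $4P/\sqrt N$. The total is $O(P^{-2})$ when $C$ is large.

Let $E_1$ be what remains. Take $x\in E_1$ and $u\le t\le\tau(x)$ as in the statement. For each $S$, let $v<v^+$ be the consecutive $|S|$-cuts surrounding $[\tau'(x),\tau(x)]$. Then $v\le u\le t<v^+$, so
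$$\tilde b_t^S\le\Lambda\tilde b_{v^+}^S\le2\Lambda b_{v^+}^S\le4\Lambda b_v^S\le4\Lambda^2b_u^S.$$

Define $q_Q$ by taking $q_S$ to be the law of $\ell_S$ given $\mathcal B_S$ and $x_j\in Q_j$, chosen arbitrarily on null conditions. Then $q_Q(\ell(x)\mid x_V)=\prod_Sb_u^S$. The chain rule gives $p(\ell\mid x_V,Z_t)=\prod_S\tilde b_t^S$. This proves (1) with a suitable $K=P^{O(1)}$. ∎

## 4. Proof of Proposition 3

We induct on $|J|$, allowing $C$ to grow at each step. If $J=\emptyset$, then $G=1$ and there is nothing to prove. Otherwise fix $j\in J$, rescale $Q_0$ to $[0,1)^k$, and apply Lemma 6. Set
$$\eta=\frac1{KP^2},\qquad\varepsilon=\frac{\eta^2}K,\qquad M=2^k\varepsilon^{1-2^k},\qquad n=\lceil Ne^K/\eta\rceil.$$
Both $M$ and $\log n$ are $P^{O(1)}$.

Fix a cube $Q$ whose depth is a cut. Fix also one of the at most $k+1$ dyadic intervals $I^*$ of that depth that meet $s(Q)$. Let $E_2$ consist of the points of $E_1$ assigned to $Q$ in Lemma 6 for which $s(x)\in I^*$.

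The cubes $Q$ have total measure at most $K$. So it suffices to prove
$$\int_{E_2}|A_\tau G-A_{\tau'}G|=O(\eta|Q|),\tag{3}$$
since the full integral is then $O(P^{-2})\le1/P$. From now on only marked cubes inside $Q$ are used, and $q=q_Q$.

Any $\theta=(x_V,\ell)$ determines values $\pi_i(\theta)$ for all $i\in[k]$. For $z\in Q_j$, let $(x_V,z)$ be the point whose $j$-th coordinate is $z$. Put
$$F(y,\theta)=\prod_iu_{ij}\big(y,x_{-i,-j},\pi_i(\theta)\big),$$
$$R(y,\theta,z)=\prod_{l\in J\setminus\{j\}}\prod_iu_{il}\big(y,(x_V,z)_{-i,-l},\pi_i(\theta)\big).$$
The labels in $R$ are read from $\theta$ and do not vary with $z$. We have $G(y,x)=F(y,\theta(x))\,R(y,\theta(x),x_j)$.

### Step 1. Approximating $F$ in the model

In this step $\theta$ has law $q$, and $y$ is independent and uniform in $I^*$.

Call $(I,B)$ *admissible for $\theta$* if $I\subset I^*$ is dyadic, $B$ is a marked cube of the same depth, $x_V\in B_V$, and $s(B)$ meets $I$. A *strategy* consists of:

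- a list of grid points $z_{B,1},\dots,z_{B,n}\in B_j$ for each marked $B$;
- for each $\theta$, a set of selected quadruples $(I,B,h,\pm)$, where $(I,B)$ is admissible, $1\le h\le n$, and the intervals $I$ are disjoint.

There are finitely many strategies. For $y$ in a selected interval $I$, define
$$\sigma(y,\theta)=t(I),\qquad\xi(y,\theta)=\pm R(y,\theta,z_{B,h}).$$
For other $y$, set $\sigma=\infty$ and $\xi=0$.

Consider a random strategy independent of $(y,\theta)$. We generate it and $\theta$ from independent variables $\zeta_S$, indexed by the nonempty sets $S\subset[k]$, as follows.

- For $i\in V$, let $\zeta_{\{i\}}=x_i$.
- For $S\subsetneq V$, let $\zeta_{S\cup\{j\}}$ be uniform in $[0,1]$. Sample from $q_S$ by a rule $\ell_S=\Phi_S\big(x_S,(\ell_{S'})_{S'\subsetneq S},\zeta_{S\cup\{j\}}\big)$.
- Let $\zeta_{[k]}$ be the strategy. The remaining $\zeta_S$ are constant.

Take independent copies $\zeta_S^\nu$ for $\nu\in\{0,1\}^S$. For $\omega\in\{0,1\}^k$, the variables $(\zeta_S^{\omega|_S})_S$ generate a pair $\theta^\omega$ and a strategy. Together with $y$, these give $\sigma^\omega$ and $\xi^\omega$.

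The $i$-th factor of $F$ involves no $\zeta_S$ with $i\in S$. Apply Cauchy–Schwarz $k$ times, at the $i$-th application duplicating all variables whose index set contains $i$. Then apply Jensen's inequality in $y$. This gives
$$|\mathbb E\,F\xi|^{2^k}\le\mathbb E\prod_{\omega\in\{0,1\}^k}\xi^\omega.\tag{4}$$

Let $\rho$ be the collection of all $\zeta_S^\nu$ with $\nu\ne0$. It is independent of $\theta=\theta^0$ and of the strategy at $\omega=0$. It contains the strategies at all $\omega\ne0$.

Each $\theta^\omega$ is a function of $\theta$ and $\rho$. Indeed, $\ell_S^\omega=\ell_S$ if $\omega$ vanishes on $S\cup\{j\}$. Otherwise $\ell_S^\omega$ is computed recursively by $\Phi_S$ using a component of $\rho$. This rule defines $\theta^\omega$ for every $\theta$.

If $\omega_j=1$, the rule uses only $x_V$ and $\rho$. If $\omega_i=1$ with $i\in V$, it uses only $x_{V\setminus\{i\}}$, the $\ell_S$ with $i\notin S$, and $\rho$. Consequently:

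> **(F)** If $\rho$ is fixed and $\omega_i=1$, then $\theta^\omega$, evaluated at $\theta=\theta(x)$, does not depend on $x_i$.

Define
$$g_t^\rho(y,\theta)=\frac{\mathbf 1[\sigma^\omega\le t\text{ for all }\omega\ne0]}{1+\#\{\omega\ne0:\sigma^\omega=t\}}\prod_{\omega\ne0}\xi^\omega.$$
Share the product in (4) equally among the vertices $\omega$ at which $\sigma^\omega$ is largest. The joint law is invariant under reflections of $\{0,1\}^k$, so every vertex receives the same expected share. Hence the right side of (4) equals $2^k\,\mathbb E[g_\sigma^\rho\,\xi]$, where the integrand is zero when $\sigma=\infty$. With $\chi=|\mathbb E F\xi|$, we obtain
$$\mathbb E\big[(F-Mg_\sigma^\rho)\xi\big]\le\chi-\varepsilon^{1-2^k}\chi^{2^k}\le\varepsilon.$$

Thus every random strategy has a response, namely a law for $\rho$, with expected payoff at most $\varepsilon$. Only finitely many functions $g^\rho$ occur. By the minimax theorem for finite games, there is one law for $\rho$ such that $g_t=M\,\mathbb E_\rho g_t^\rho$ satisfies
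$$\mathbb E_{y,\theta}\big[(F-g_\sigma)\xi\big]\le\varepsilon\qquad\text{for every strategy.}\tag{5}$$

### Step 2. Returning to the true distribution

For $(I,B)$ admissible for $\theta$, call $z\in B_j$ *exceptional* if
$$\big|\big\langle(F-g_{t(I)})(\cdot,\theta)\,R(\cdot,\theta,z)\big\rangle_I\big|>\eta.$$
Call $I$ *bad for $\theta$* if, for some admissible $(I,B)$, the exceptional points have density at least $1/n$ in $B_j$.

For each maximal bad interval, fix such a $B$. Draw all the lists uniformly at random. Whenever the list for $B$ contains an exceptional point, select that point with the favorable sign. For each interval this happens with probability at least $1/2$. So (5) gives
$$\mathbb E_{\theta\sim q}\sum_{I\text{ maximal bad}}\frac{|I|}{|I^*|}\le\frac{2\varepsilon}\eta=\frac{2\eta}K.\tag{6}$$

First discard the points $x\in E_2$ for which $I_{\tau(x)}(s(x))$ is contained in an interval that is bad for $\theta(x)$. To count them, fix $\theta=(x_V,\ell)$ and a maximal bad interval $I$.

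The values $x_j$ with $s(x)\in I$ lie in two dyadic intervals of depth $t(I)$. If one of these contains a discarded point belonging to $(\theta,I)$, then $t(I)\le\tau$ at that point. So (1) bounds the density of the label value $\ell$ on that interval by $Kq(\ell\mid x_V)$. These points therefore have one-dimensional measure at most $2K|I|\,q(\ell\mid x_V)$. By (6), we discard measure at most $4\eta|Q|$.

Next fix a marked cube $B$ and $x_V\in B_V$. There are at most $e^K$ values of $\ell$ and at most $k+1$ admissible intervals. For each choice in which the interval is not bad, discard the points whose coordinate $x_j$ is exceptional. Since $\sum_B|B|\le N|Q|$, this costs at most $(k+1)e^KN|Q|/n=O(\eta|Q|)$.

Put $G_t^\rho(y,x)=g_t^\rho(y,\theta(x))\,R(y,\theta(x),x_j)$. For every remaining $x$ and $t\in\{\tau'(x),\tau(x)\}$, the pair $(I_t(s(x)),B_t(x))$ is admissible and $x_j$ is not exceptional. Therefore
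$$\big|A_tG(x)-M\,\mathbb E_\rho A_tG_t^\rho(x)\big|\le\eta.$$
To prove (3), it now suffices to show that, for each fixed $\rho$,
$$\int_{E_2}\big|A_\tau G_\tau^\rho-A_{\tau'}G_{\tau'}^\rho\big|=O(\eta|Q|/M).\tag{7}$$

### Step 3. Applying the induction hypothesis

Let $W=\lceil PM/\eta\rceil$ and $U=\lceil N/W\rceil$. For large $C$ we have $N\ge W^2$, so $\sqrt N\le U\le2N/W$.

Call a marked cube a *restart cube* if the number of marked cubes in $Q$ strictly containing it is divisible by $U$. The restart cubes have total measure at most $W|Q|$.

For $x\in E_2$, let $\hat B$ be the smallest restart cube containing $B_{\tau'(x)}(x)$. Put $\hat t=t(\hat B)$ and $\hat I=I_{\hat t}(s(x))$. By (T2), at most $2U$ of the cubes $B_t(x)$ with $\hat t\le t\le\tau(x)$ are marked.

For each $\omega\ne0$, fix an index $i(\omega)$ with $\omega_{i(\omega)}=1$. Let $\sigma^\omega(x)$ be the value of $\sigma^\omega$ at $y=s(x)$ and $\theta=\theta(x)$. By (F), this is an $i(\omega)$-stopping time on $Q$. By Lemma 4, the points with $\hat t\le\sigma^\omega(x)\le\tau(x)$ for some $\omega\ne0$ have measure $O(P|Q|/W)$. Since $|G_t^\rho|\le1$, we may discard them in (7).

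If some $\sigma^\omega(x)>\tau(x)$, both terms in (7) vanish at $x$.

Otherwise all $\sigma^\omega(x)<\hat t$. The strategy at each $\omega\ne0$ then selects for $\theta^\omega$ an interval $I^\omega\supset\hat I$, a cube $B^\omega$, and a point $z^\omega$ from its list for $B^\omega$. For $y\in\hat I$, both $G_\tau^\rho$ and $G_{\tau'}^\rho$ equal
$$\hat G(y,x)=R(y,\theta(x),x_j)\prod_{\omega\ne0}R(y,\theta^\omega,z^\omega),$$
up to a common sign that does not depend on $y$.

Fix $(\hat B,\hat I)$. Define $\hat G$ on all of $\hat B$ by this formula, replacing the factor for $\omega$ by $1$ when no selected interval contains $\hat I$. We claim that $\hat G$ is a $(J\setminus\{j\},P')$-kernel with $P'=P^{O(1)}$.

Introduce the label
$$\lambda^\omega=\big(z^\omega,(\pi_i(\theta^\omega))_{i\in[k]}\big),$$
with a dummy value when no selected interval contains $\hat I$. By (F), it is a function of $x_{-i(\omega)}$.

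To count its values, note that, as $x$ ranges over $\hat B$, the point $x_V^\omega$ stays in one dyadic cube of depth $\hat t$. Choose $x^*\in\mathbb R^k$ with $x_V^*$ in that cube and $s(x^*)\in\hat I$. Every possible $B^\omega$ has $x_V^*\in B_V^\omega$. Also $s(B^\omega)$ meets $I^\omega$, which contains $s(x^*)$. Hence $x^*\in3kB^\omega$. By (T1) there are at most $N$ possible cubes $B^\omega$, so $\lambda^\omega$ takes at most $1+Nne^{kP}$ values.

For $l\in J\setminus\{j\}$, the factor of $R(y,\theta^\omega,z^\omega)$ with index $l$ depends only on $y$, $x_{-i(\omega),-l}$ and $\lambda^\omega$. So the claim holds with the labels
$$\pi_i'=\big(\pi_i,(\lambda^\omega)_{\omega:\,i(\omega)=i}\big).$$

Enlarge $P'=P^{O(1)}$ so that $P'\ge WM/\eta$. For large $C$, the induction hypothesis applies on $\hat B$ with parameters $(N,P')$. It bounds the contribution of $(\hat B,\hat I)$ to (7) by $|\hat B|/P'$. The sum of these contributions is at most
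$$(k+1)W|Q|/P'=O(\eta|Q|/M).$$
This proves (7), and with it Proposition 3. ∎

## 5. Averages on the real line

Fix nonzero reals $c_1,\dots,c_k$; constants may now depend on them. For measurable $f_i:\mathbb R\to[-1,1]$, put
$$a_t(X)=2^t\int_0^{2^{-t}}\prod_if_i(X+c_iv)\,dv.$$

A *tree* is a finite family $\mathcal F$ of dyadic subintervals of $[0,1)$ that includes $[0,1)$. Its *height* is the largest number of members containing one point. For a member $I\ne[0,1)$, let $I^+$ be the smallest member strictly containing $I$, and put
$$\Delta_I=|a_{t(I)}-a_{t(I^+)}|.$$

**Proposition 7.** There is $b>0$ with the following property. Let $\mathcal F$ have height at most $L$. For its members $I\ne[0,1)$, let $E_I\subset I$ be pairwise disjoint measurable sets with $|E_I|\le|I|/L$. Then
$$\sum_I\int_{E_I}\Delta_I=O(L^{-b}).$$

*Proof.* We may assume that $L$ is large. By approximation, we may assume that the $E_I$ are finite unions of intervals, with $|E_I|\le2|I|/L$. Let $b<1/2$ be small, and let $\delta$ be a power of two comparable to $L^{-b}$.

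**Pruning.** Fix a large odd integer $C_1$, and let
$$n_t(X)=\#\{I\in\mathcal F:t(I)\le t,\ X\in C_1I\}.$$
The function $n_{t(I)}$ has a constant value $n(I)$ on $I$. We have $\int\sup_tn_t\le C_1L$, and telescoping gives
$$\sum_I|I|\big(n(I)-n(I^+)\big)\le C_1L.$$

Replace $E_I$ by the empty set whenever $n(I)>L/\delta$ or $n(I)-n(I^+)>\sqrt L$. By the two bounds just stated, this removes measure $O(\delta+L^{-1/2})=O(\delta)$. Let $\mathcal F_1=\{I\in\mathcal F:n(I)\le L/\delta\}$. This family is closed under $I\mapsto I^+$.

**The test.** Fix $X_0\in\mathbb R$ and put $X(x)=X_0+\sum_ic_ix_i$. Mark a dyadic cube $B\subset[0,1)^k$ if $X(B)$ meets a member of $\mathcal F_1$ of depth $t(B)$.

Let $E$ consist of the grid points of $[0,1)^k$ with $X(x)\in E_I$ for some $I$. At such a point set $\tau=t(I)$ and $\tau'=t(I^+)$. We may assume that $E$ is nonempty, so $[0,1)^k$ is marked. For large $D$, this is an $(N,P)$-test with $N=C_2L/\delta$ and $P=C_3\delta^{-3}$, for suitable constants $C_2,C_3$. We check the three conditions.

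(T1) Suppose that $3kB$ and $3kB'$ share a point, where $B,B'$ are marked and $t(B')\le t(B)$. Their associated intervals satisfy $I\subset C_1I'$. Among the marked cubes whose dilates contain a given point, take $B$ deepest. Then at most $n(I)\le L/\delta$ depths occur among these cubes, and each depth contributes $O(1)$ cubes.

(T2) Each marked $B_t(x)$ with $\tau'<t\le\tau$ gives a member $I'\in\mathcal F$ of depth $t$ with $X(x)\in C_1I'$. So there are at most $n(I)-n(I^+)\le\sqrt L$ such depths.

(T3) The map $X$ sends an $i$-line of a marked cube $B$ to an arithmetic progression filling an interval of length $|c_i|2^{-t(B)}$. Hence, as $D\to\infty$ and uniformly in $X_0$,
$$\kappa_B(t)\le O(2^{t(B)})\,\Big|X(B)\cap\bigcup_{t(I)=t}E_I\Big|+o(1).$$
This is $O(1/L)$ for $t=t(B)$. Its sum over the finitely many depths occurring in $\mathcal F$ is $O(1)$, because the $E_I$ are disjoint.

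If $b$ is small enough and $L$ is large, then $P^C\le N\le e^P$.

**The kernel.** Put
$$G(y,x)=\prod_if_i\big(X(x)+c_i(y-s(x))\big).$$
The $i$-th factor does not depend on $x_i$. So $G$ is a $([k],P)$-kernel with constant labels, and Proposition 3 applies for every $\beta$.

If the fractional part of $2^ts(x)$ is less than $\delta$, then $|A_tG(x)-a_t(X(x))|\le2\delta$. Choose $\beta$ uniformly in $[0,1)$. Requiring this for both $t=\tau'(x)$ and $t=\tau(x)$ forces at most $2\log_2(1/\delta)$ binary digits of $s(x)$ to vanish. So it happens with probability at least $\delta^2$. Averaging Proposition 3 over $\beta$ gives
$$\int_E\big|a_\tau(X(x))-a_{\tau'}(X(x))\big|\le4\delta+\delta^{-2}/P=O(\delta).$$
Integrating over $|X_0|\le1+\sum_i|c_i|$ completes the proof. ∎

For a tree $\mathcal F$ and $X\in[0,1)$, let $a_t^{\mathcal F}(X)=a_{t(I)}(X)$, where $I$ is the smallest member containing $I_t(X)$.

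**Lemma 8.** If $\mathcal F$ has height at most $L$, with $L\ge8$, then there is a tree $\mathcal F'\subset\mathcal F$ of height at most $3L/4$ such that
$$\sup_t|a_t^{\mathcal F}-a_t^{\mathcal F'}|\le L^{-b/2}$$
outside a set of measure $O(L^{-b/2})$.

*Proof.* Process the members $I\ne[0,1)$ in any order. Consider the part of $\{X\in I:\Delta_I(X)>L^{-b/2}\}$ not covered by the sets already chosen. If it has measure at most $|I|/L$, let $E_I$ be all of it. Otherwise let $E_I$ be a subset of it of measure $|I|/L$, and call $I$ *heavy*.

Proposition 7 gives $\sum_I|E_I|=O(L^{-b/2})$. Hence the heavy intervals have total length $O(L^{1-b/2})$. Let $Y$ consist of $\bigcup_IE_I$ together with the points lying in more than $L/8$ heavy intervals. Then $|Y|=O(L^{-b/2})$.

Keep the heavy intervals and the intervals with an even number of strict ancestors in $\mathcal F$. A point outside $Y$ lies in at most $L/2+1+L/8\le3L/4$ kept intervals. Obtain $\mathcal F'$ by deleting each kept interval that is contained in more than $3L/4$ kept intervals, counting itself. This deletion affects only points of $Y$.

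Let $X\in I\setminus Y$ with $I\in\mathcal F\setminus\mathcal F'$. Then $I^+\in\mathcal F'$ and $I$ is not heavy. So $\Delta_I(X)\le L^{-b/2}$, which gives the claim. ∎

**Corollary 9.** For every $D_0$ and $0<\epsilon<1$, the sequence $(a_t(X))_{0\le t\le D_0}$ has at most $C\epsilon^{-C}$ jumps of size $\epsilon$ outside a subset of $[0,1)$ of measure $\epsilon$. The constant does not depend on $D_0$ or on the $f_i$.

*Proof.* Start with the tree of all dyadic intervals of depth at most $D_0$. Fix $L_0\ge8$, and choose $m_0$ with $(4/3)^{m_0}L_0>D_0+1$. Apply Lemma 8 successively with $L=(4/3)^mL_0$ for $m=m_0,\dots,1$.

The errors and the exceptional measures both sum to $O(L_0^{-b/2})$. This is at most $\epsilon/2$ if $L_0$ is a large multiple of $\epsilon^{-2/b}$. Outside the exceptional set, $t\mapsto a_t(X)$ is then within $\epsilon/2$ of a step function with at most $L_0$ steps. ∎

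## 6. The ergodic theorems

We may assume $k\ge2$, by adding the function $1$.

**Proof of Theorem 2.** We use Calderón's transference argument [C]. Fix $D_0$ and put $h=\lambda2^{D_0}$. For each $x\in\Omega$, apply Corollary 9 to the functions $X\mapsto f_i(T^{hX}x)$. For these functions,
$$a_t(X)=\mathcal A_{h2^{-t}}(T^{hX}x).$$
Fubini's theorem and the invariance of $\mu$ give the jump bound for $(\mathcal A_{\lambda2^n})_{0\le n\le D_0}$. Letting $D_0\to\infty$ gives it for the whole sequence. Since $\epsilon$ is arbitrary, $\mathcal A_{\lambda2^n}$ converges almost everywhere for each $\lambda$.

It remains to see that the limit does not depend on $\lambda$. Tao's theorem [T] states that $\frac1N\sum_{n<N}\prod_ig_i\circ T_i^n$ converges in $L^2$ for commuting invertible probability-preserving $T_i$ and bounded $g_i$. Apply it with $T_i=T^{c_i}$ and $g_i=f_i\circ T^{c_iv}$, and integrate over $v\in[0,1]$. This shows that $\mathcal A_N$ has an $L^2$ limit $\mathcal A$.

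Hence, almost everywhere, $\mathcal A_{2^{n/m}}\to\mathcal A$ as $n\to\infty$ for every integer $m\ge1$. Finally, $|\mathcal A_N-\mathcal A_{N'}|\le2(1-N/N')$ for $N\le N'$. Letting $m\to\infty$ gives $\mathcal A_N\to\mathcal A$ almost everywhere. ∎

**Proof of Theorem 1.** Factors with $\alpha_i=0$ can be removed. Suppose first that the $f_i$ are bounded. By multilinearity we may take them to have values in $[-1,1]$.

Consider the suspension flow
$$(x,u)\mapsto\big(T^{\lfloor u+v\rfloor}x,\{u+v\}\big)$$
on $\Omega\times[0,1)$. Apply Theorem 2 to the functions $f_i(x)$ with speeds $\alpha_i$, together with $\mathbf 1_I(u)$ with speed $1$, for every rational interval $I\subset(0,1)$. For almost every $x$ and almost every $u$, all the averages
$$\frac1{N|I|}\int_0^N\mathbf 1_I(\{u+v\})\prod_if_i\big(T^{\lfloor u+\alpha_iv\rfloor}x\big)\,dv\tag{8}$$
converge.

Fix such an $x$ and a small such $u$. Choose $I\ni u$ with $|I|\max_i|\alpha_i|<u$. The integrand is supported on $v\in n+(I-u)$ with $n\in\mathbb Z$. There we have $\lfloor u+\alpha_iv\rfloor=\lfloor\alpha_in\rfloor$ unless $\{\alpha_in\}>1-2u$.

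The density of these exceptional $n$ tends to zero with $u$. For irrational $\alpha_i$ this follows from equidistribution, and for rational $\alpha_i$ there are none once $u$ is small. So the limit superior of the difference between (8) and the averages of Theorem 1 tends to zero with $u$. Those averages therefore converge at $x$.

For $f_i\in L^{p_i}$, Hölder's inequality gives
$$\sup_N\frac1N\sum_{n\le N}\prod_i|f_i|\circ T^{\lfloor\alpha_in\rfloor}\le C\prod_i\big(M_T|f_i|^{p_i}\big)^{1/p_i}.$$
Here $M_T$ is the two-sided ergodic maximal function, and a factor with $p_i=\infty$ means $\|f_i\|_\infty$. By the maximal ergodic theorem, the supremum over $N$ of the error caused by truncating the $f_i$ tends to zero in measure as the truncation level grows. The general case follows from the bounded case. ∎
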